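# Ext-vanishing and local periods for integrable representations of p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a reductive subgroup of a reductive group $G$ over a non-archimedean local field. Let $V$ be an admissible representation of $G$ whose matrix coefficients are integrable over $H$. We prove that $\operatorname{Ext}^i_H(V,\mathbb C)=0$ for $i>0$, and that integration of matrix coefficients is a nondegenerate pairing on $H$-coinvariants. This settles the Ext-vanishing conjecture for all tempered and strongly tempered reductive pairs. We prove the same results for Whittaker inductions along even nilpotent orbits. The proof is an equivariant version of Meyer's contraction along geodesics in the Bruhat–Tits building.

## 1. Introduction

### 1.1. The problem

Let $F$ be a non-archimedean local field, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field of order $q$. Let $G$ be the group of $F$-points of a connected reductive group, with centre $Z_G$. Representations are smooth and complex, and $\tilde V$ is the contragredient of $V$.

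Let $H\subset G$ be a closed unimodular subgroup, $\chi$ a smooth character of $H$, and $Z$ a closed cocompact subgroup of $H\cap Z_G$. Let $V$ be an admissible representation of $G$ on which $Z$ acts by $\chi$. Write $V_{H,\chi}$ for the coinvariants of $V\otimes\chi^{-1}$, and put
$$m(V,\chi)=\dim\operatorname{Hom}_H(V,\chi)\in\mathbb N\cup\{\infty\},$$
$$\operatorname{Ext}^i(V,\chi)=\operatorname{Ext}^i_{H/Z}(V\otimes\chi^{-1},\mathbb C)=H_i(H/Z,V\otimes\chi^{-1})^*.$$
Call $V$ **$(H,\chi)$-integrable** if the local period
$$I(v,\tilde v)=\int_{H/Z}\langle hv,\tilde v\rangle\,\chi(h)^{-1}\,dh$$
converges absolutely for all $v\in V$ and $\tilde v\in\tilde V$. It then descends to a pairing $V_{H,\chi}\times\tilde V_{H,\chi^{-1}}\to\mathbb C$.

For reductive $H$, we follow [Wan] and call $(G,H)$ *tempered* if all discrete series are integrable, and *strongly tempered* if all tempered representations are. There are two basic problems.

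**Ext-vanishing conjecture.** If $(G,H)$ is tempered (resp. strongly tempered) and $V$ is a discrete series (resp. tempered), then $\operatorname{Ext}^i(V,\chi)=0$ for $i>0$.

Prasad conjectured this for the Gross–Prasad pairs [Pr, Conj. 7.1]. In general it is suggested by Wan's conjectural multiplicity formulas [Wan]. It is formulated for symmetric pairs in [Ya, §1.1].

**Period problem.** If $V$ is integrable and $m(V,\chi)\ne0$, is $I$ nonzero? Does $I$ produce all invariant linear forms? See [GO, §1].

### 1.2. Previous results

Apart from supercuspidal representations, the best results on Ext-vanishing that I know concern particular families:

- the diagonal $H\subset H\times H$, for a discrete series tensored with a tempered representation (Meyer [Me]; see also [SS]);
- $(\mathrm{GL}_{n+1}\times\mathrm{GL}_n,\mathrm{GL}_n)$, for generic representations (Chan–Savin [ChS]);
- the orthogonal and unitary Gan–Gross–Prasad pairs, using the local Langlands correspondence (R. Chen [Ch]);
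- the triple product (Cai–Fan [CF]);
- $(\mathrm{GL}_{2n},\mathrm{GL}_n\times\mathrm{GL}_n)$ and $(\mathrm{GL}_n(E),\mathrm{GL}_n(F))$, for discrete series (Yang [Ya]).

For tempered representations of Gan–Gross–Prasad pairs, the period problem was solved by Waldspurger [W2] and Beuzart-Plessis [BP1]. Sakellaridis and Venkatesh [SV, §6.4] treat strongly tempered wavefront spherical varieties of split groups. They obtain all invariant forms on discrete series, and nonvanishing for other tempered representations under a multiplicity one hypothesis. C. Zhang [Zh] treats discrete series for very strongly discrete symmetric pairs.

### 1.3. New results

**Theorem A.** *Let $H$ be the group of $F$-points of a reductive subgroup, not necessarily connected. If $V$ is admissible and $(H,\chi)$-integrable, then:*

1. *$\operatorname{Ext}^i(V,\chi)=0$ for all $i>0$.*
2. *The pairing $I:V_{H,\chi}\times\tilde V_{H,\chi^{-1}}\to\mathbb C$ is nondegenerate on both sides. In particular, if $m(V,\chi)<\infty$, every element of $\operatorname{Hom}_H(V,\chi)$ has the form $I(\cdot,\tilde v)$.*

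This solves both problems for every reductive subgroup. The field may have any characteristic, $H$ need not be spherical, and $V$ need not be unitary or irreducible.

By the integrability results of [GO], the theorem covers discrete series for every Galois pair $(G'(E),G'(F))$. It also covers tempered representations for $(\mathrm{GL}_n,\mathrm O_n)$, $(\mathrm U_n,\mathrm O_n)$ and $(\mathrm{Sp}_{2n},\mathrm U_n)$.

The exponent $1$ in the integrability hypothesis is sharp. For $G=H=\mathrm{SL}_2(F)$, the coefficients of the Steinberg representation lie in $L^p$ for every $p>1$, but $\operatorname{Ext}^1(\mathrm{St},\mathbb C)\neq0$.

**Corollary B.** *In the situation of Theorem A:*

1. *$m(V,\chi)=m(\tilde V,\chi^{-1})$.*
2. *There are functions $\varphi_e\in C_c^\infty(G)$, independent of $V$, such that $m(V,\chi)=\lim_{e\to\infty}\operatorname{tr}(\varphi_e\mid V)$.*
3. *If $\tau$ is an admissible representation of a Levi subgroup, then $m(\operatorname{Ind}_P^G(\tau\otimes\eta),\chi)$ is constant on every connected set of unramified characters $\eta$ for which the induced representation is integrable.*

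For Whittaker inductions, assume $\operatorname{char}F=0$. Let $\iota:\mathrm{SL}_2\to G$ be a nontrivial algebraic homomorphism, and put $\lambda(t)=\iota(\operatorname{diag}(t,t^{-1}))$. Assume that $\lambda$ has only even weights on the Lie algebra, so $\mathfrak g=\bigoplus_j\mathfrak g_{2j}$. Let $f\in\mathfrak g_{-2}$ be the image of the standard lower nilpotent element. Let $P=MN$ be the parabolic subgroup with $\mathfrak m=\mathfrak g_0$ and $\mathfrak n=\bigoplus_{j>0}\mathfrak g_{2j}$.

The Killing form $\kappa$ gives a homomorphism $\xi:N\to F$, $\xi(\exp X)=\kappa(f,X)$. Let $\psi$ be an additive character that is trivial on $\mathcal O$ but not on $\varpi^{-1}\mathcal O$. Let $L$ be a reductive subgroup centralizing $\iota$. Put $H=LN$, and let $\chi$ be a unitary character of $H$ extending $\psi\circ\xi$. The group $H$ is the increasing union of the open subgroups
$$H_k=LN_k,\qquad N_k=\{n\in N:2\varpi^k\xi(n)\in\mathcal O\},\qquad k\geq1.$$
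Let $\Xi^M$ be the Harish-Chandra function of $M$. Put $\varsigma(g)=1+\log\max(\|\operatorname{Ad}g\|,\|\operatorname{Ad}g^{-1}\|)$.

**Theorem C.** *Suppose that $V$ is admissible and $(H_k,\chi)$-integrable for every $k$. Then the periods over $H_k/Z$ stabilize pointwise to a pairing $I$, and both conclusions of Theorem A hold for $H$. The hypothesis holds in each of the following cases:*

- *(a) $V$ is irreducible and tempered, and $(M,L)$ is strongly tempered, that is, $\int_{L/Z}\Xi^M<\infty$.*
- *(b) $V$ is a discrete series, and $\int_{L/Z}\Xi^M\varsigma^{-d}<\infty$ for some $d$.*

Theorems A and C together cover all ten strongly tempered models in [WZ, Table 1], including the Ginzburg–Rallis model and the $E_7$ model. We do not treat archimedean fields or Whittaker inductions that do not come from an even nilpotent orbit. Nor do we identify the limit in Corollary B with Wan's geometric multiplicity.

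### 1.4. Method and credit

Meyer [Me] builds a contracting homotopy from the geodesics to a base point of the building. The Iwahori factorization of congruence subgroups keeps this homotopy uniformly smooth, so that it extends to a completion.

We use this idea on an $H$-invariant convex subset of the building of $G$. The new step is to sum one-step geodesic homotopies over *all* base facets, weighted by Euler characteristics. The sum is $H$-equivariant, and on coinvariants it converges because the matrix coefficients are integrable.

The coefficient systems are those of Schneider–Stuhler [SS]. Their restriction to convex subcomplexes, and alternating sums of their idempotents, were studied by Meyer–Solleveld [MS]. Another geodesic contraction is in [BS]. Lemma 2 is a version, for convex sets, of the formula for the unit of the face algebra of an affine arrangement (see [ABM]). The use of Jacquet integrals and positivity in Lemma 6 follows an idea of Beuzart-Plessis [BP2, Appendix B].

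## 2. Two lemmas on the building

Let $\mathcal B$ be the reduced Bruhat–Tits building of $G$. It is a locally finite polysimplicial complex and a CAT(0) space. Facets are relatively open, and $\tau\le\sigma$ means $\tau\subset\bar\sigma$.

For facets $\rho,\sigma$, choose $x\in\rho$ and $y\in\sigma$. The *Tits product* $\rho\sigma$ is the facet containing the point $x+t(y-x)$ of the geodesic $[x,y]$ for all small $t>0$. In an apartment containing both facets, an affine root has on $\rho\sigma$ the sign it has on $\rho$, unless that sign is zero. In that case it has the sign it has on $\sigma$. Hence $\rho\le\rho\sigma$, and
$$\sigma\le\sigma'\quad\Longrightarrow\quad \sigma\sigma'=\sigma',\qquad \rho\sigma\le\rho\sigma',\qquad(\rho\sigma)\sigma'=\rho\sigma'.\tag{1}$$

Fix an integer $e\ge0$. For $x\in\sigma$, let $U_\sigma=G_{x,e+}$ be the Moy–Prasad group, with the valuation of $F$ normalized to have value group $\mathbb Z$. We use the following standard facts ([MP], [KP, Ch. 13]; compare [SS, I.2]).

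- The group $U_\sigma$ is compact and open, depends only on $\sigma$ and $e$, and fixes $\bar\sigma$ pointwise. We have $gU_\sigma g^{-1}=U_{g\sigma}$, and $U_\tau\subset U_\sigma$ if $\tau\le\sigma$. As $e$ grows, the groups $U_\sigma$ decrease and form a neighbourhood basis of $1$.
- Fix an apartment and a positive system of roots. For $x$ in the apartment, $G_{x,e+}=U_x^-U^0U_x^+$. Here $U^0$ is independent of $x$, and $U_x^\pm$ is generated by the affine root groups $U_a$ with $a(x)>e$ and gradient of sign $\pm$.

Let $p_\sigma$ be averaging over $U_\sigma$, and put $V_\sigma=p_\sigma V$.

**Lemma 1.** *If $v\in V_\sigma$, then $p_\rho v=p_{\rho\sigma}v$ for every facet $\rho$.*

*Proof.* Take $x\in\rho$, $y\in\sigma$ and $z\in\rho\sigma\cap[x,y]$ in one apartment. Choose a positive system with $\alpha(y-x)\ge0$ for all positive roots $\alpha$. Then $U_z^-\subset U_x^-$ and $U_z^+\subset U_y^+$. Since also $U_\rho\subset U_{\rho\sigma}$, we get
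$$U_{\rho\sigma}=U_\rho\cdot(U_{\rho\sigma}\cap U_\sigma).$$
The second factor fixes $v$. ∎

Let $\Sigma\subset\mathcal B$ be a nonempty closed convex set. It need not be a subcomplex. Let $\mathcal F$ be the set of facets meeting $\Sigma$. By convexity, $\mathcal F$ is closed under the Tits product.

On a Euclidean space, the span of the indicator functions of compact convex sets carries a unique linear functional $\operatorname{eu}$ with $\operatorname{eu}(1_K)=1$ for every nonempty compact convex $K$ [Ba, Theorem I.7.4]. Since $1_\rho=\sum_{\tau\le\rho}(-1)^{\dim\rho-\dim\tau}1_{\bar\tau}$, we may define, in any apartment containing $\rho$,
$$\mu(\rho)=\operatorname{eu}(1_{\rho\cap\Sigma})=\sum_{\tau\le\rho,\ \bar\tau\cap\Sigma\neq\emptyset}(-1)^{\dim\rho-\dim\tau}.$$
The function $\mu$ is bounded, is supported on $\mathcal F$, and is invariant under the stabilizer of $\Sigma$.

**Lemma 2.** *For $\sigma\in\mathcal F$ and every facet $D$,*
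$$\sum_{\rho:\ \rho\sigma=D}\mu(\rho)=\begin{cases}1&D=\sigma,\\0&D\ne\sigma.\end{cases}$$

*Proof.* Every $\rho$ in the sum is a face of $D$. So we may work in one apartment containing $D$ and $\sigma$. If $D=\sigma$, the sum runs over all faces of $\sigma$ and equals $\operatorname{eu}(1_{\bar\sigma\cap\Sigma})=1$.

Suppose that $D\neq\sigma$ and that the sum is not empty. Then every affine root vanishing on $D$ vanishes on $\sigma$. Pick $y\in\sigma\cap\Sigma$. Let $\mathcal A$ be the finite set of affine roots $a$ with $a|_D>0$ and $a(y)\le0$. It is nonempty because $D\ne\sigma$.

Let $K$ be the intersection of the half-spaces $\{a\ge0\}$, over all affine roots $a$ that are nonnegative on $D\cup\sigma$. It is compact and convex, and it contains $y$. We claim that
$$\bigcup_{\rho\sigma=D}\rho=K\cap\bigcap_{a\in\mathcal A}\{a>0\}.$$
To see this, orient each wall so that its affine root $a$ is nonnegative on $D$. Both sides impose the following conditions:

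- $a=0$, if $a$ vanishes on $D$;
- $a\ge0$, if $a$ is positive on both $D$ and $\sigma$;
- $a>0$, if $a\in\mathcal A$.

The sum is therefore
$$\operatorname{eu}\Big(1_{K\cap\Sigma}\prod_{a\in\mathcal A}(1-1_{a\le0})\Big)=\sum_{J\subset\mathcal A}(-1)^{|J|}\operatorname{eu}\big(1_{K\cap\Sigma\cap\{a\le0\ \forall a\in J\}}\big).$$
Each set on the right is compact and convex and contains $y$. So the sum equals $\sum_J(-1)^{|J|}=0$. ∎

## 3. The equivariant homotopy

### 3.1. The complex

Put
$$C_n=\bigoplus_{\sigma_0<\dots<\sigma_n\text{ in }\mathcal F}V_{\sigma_n},\qquad V_{\Sigma,e}=\sum_{\sigma\in\mathcal F}V_\sigma\subset V.$$
Write $[\sigma_0,\dots,\sigma_n;v]$ for the vector $v\in V_{\sigma_n}$ in the indicated summand. We also use this symbol for weakly increasing flags, and set it to zero if a facet is repeated. Define
$$\partial[\sigma_0,\dots,\sigma_n;v]=\sum_i(-1)^i[\sigma_0,\dots,\widehat{\sigma_i},\dots,\sigma_n;v],\qquad\epsilon[\sigma;v]=v.$$

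For $\rho\in\mathcal F$ and $c=[\sigma_0,\dots,\sigma_n;v]$, put
$$T_\rho c=[\rho\sigma_0,\dots,\rho\sigma_n;p_\rho v],\qquad S_\rho c=[\rho,\rho\sigma_0,\dots,\rho\sigma_n;p_\rho v].$$
These flags are weakly increasing by (1). The coefficients are allowed because $p_\rho v=p_{\rho\sigma_n}v$ by Lemma 1. For $v\in V$, put $s_\rho v=[\rho;p_\rho v]$. Expanding $\partial S_\rho c$ gives
$$\partial S_\rho+S_\rho\partial=T_\rho\ \text{ on }C_n\ (n\ge1),\qquad\partial S_\rho+s_\rho\epsilon=T_\rho\ \text{ on }C_0.\tag{2}$$

Since $v\in V_{\sigma_0}$, Lemma 1 and (1) give $T_\rho c=T_{\rho\sigma_0}c$. Also $T_{\sigma_0}c=c$. Lemma 2 now yields, for every facet $D$,
$$\sum_{\rho\in\mathcal F:\ \rho\sigma_0=D}\mu(\rho)T_\rho c=\begin{cases}c&D=\sigma_0,\\0&D\neq\sigma_0.\end{cases}\tag{3}$$

If $\Sigma$ is compact, then $\mathcal F$ is finite. Summing (2) with the weights $\mu(\rho)$ and using (3) shows that
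$$\cdots\to C_1\to C_0\to V_{\Sigma,e}\to0\tag{4}$$
is exact. A general $\Sigma$ is the increasing union of its intersections with closed balls, so (4) is always exact.

### 3.2. Passing to coinvariants

Let $H,Z,\chi$ be as in §1.1. Call a facet $\sigma$ *$e$-relevant* if $\chi$ is trivial on $H\cap U_\sigma$. Consider the following conditions.

- **(G1)** Stabilizers of facets in $H/Z$ are compact.
- **(G2)** $\mathcal B$ is the union of an increasing sequence of nonempty closed convex $H$-invariant sets. For every $e$, each of these sets meets only finitely many $H$-orbits of $e$-relevant facets.

**Proposition 3.** *Assume (G1) and (G2), and let $\Sigma$ be one of the sets in (G2). Let $V$ be admissible and $(H,\chi)$-integrable. Then $H_i(H/Z,V_{\Sigma,e}\otimes\chi^{-1})=0$ for $i>0$. Moreover, if $v\in V_{\Sigma,e}$ satisfies $I(v,\cdot)=0$, then $v$ has zero image in $(V_{\Sigma,e})_{H,\chi}$.*

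*Proof.* By (G1), $C_n\otimes\chi^{-1}$ is a direct sum of representations of $H/Z$ that are compactly induced from compact open subgroups. It is therefore projective. By (4), the homology in question is that of the complex $\bar C_n=(C_n)_{H,\chi}$.

Let $\boldsymbol\tau=(\tau_0<\dots<\tau_n)$ be a flag in $\mathcal F$, with stabilizer $H_{\boldsymbol\tau}$. The group $H\cap U_{\tau_n}$ acts trivially on the corresponding summand of $C_n$. So this summand has zero image in $\bar C_n$ unless $\tau_n$ is $e$-relevant. Only finitely many orbits of flags contribute, and $\bar C_n$ is finite-dimensional.

Let $\phi$ be a linear form on $\bar C_n$. Then $v\mapsto\phi[\boldsymbol\tau;p_{\tau_n}v]$ is a smooth linear form $\tilde v_{\boldsymbol\tau}\in\tilde V$. For $h\in H$,
$$\phi[h\boldsymbol\tau;p_{h\tau_n}v]=\chi(h)\langle h^{-1}v,\tilde v_{\boldsymbol\tau}\rangle.$$
Since $H/Z$ is unimodular, summing over the orbit gives
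$$\sum_{h\in H/H_{\boldsymbol\tau}}\phi[h\boldsymbol\tau;p_{h\tau_n}v]=\frac{I(v,\tilde v_{\boldsymbol\tau})}{\operatorname{vol}(H_{\boldsymbol\tau}/Z)},\tag{5}$$
and the sum converges absolutely. Hence, for every $v\in V$, the sum of $[\boldsymbol\tau;p_{\tau_n}v]$ over all flags of length $n+1$ converges absolutely in $\bar C_n$.

Now let $c=[\sigma_0,\dots,\sigma_n;v]$. By Lemma 1, each nonzero $T_\rho c$, $S_\rho c$ or $s_\rho v$ has the form $[\tau_0,\dots,\tau_j;p_{\tau_j}v]$ with $\rho\le\tau_j$. So a given flag arises from a bounded number of $\rho$. As $\mu$ is bounded, the sums
$$T=\sum_{\rho\in\mathcal F}\mu(\rho)T_\rho,\qquad S=\sum_{\rho\in\mathcal F}\mu(\rho)S_\rho,\qquad s=\sum_{\rho\in\mathcal F}\mu(\rho)s_\rho$$
converge absolutely on each vector, as maps with values in $\bar C_\bullet$.

We have $hS_\rho=S_{h\rho}h$ and $\mu(h\rho)=\mu(\rho)$, and similarly for $T_\rho$ and $s_\rho$. So all three maps factor through coinvariants. Absolute convergence allows us to group terms as in (3), which gives $T=\mathrm{id}$ on $\bar C_\bullet$. Then (2) gives
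$$\partial S+S\partial=\mathrm{id}\ \text{ on }\bar C_n\ (n\ge1),\qquad\partial S+s\epsilon=\mathrm{id}\ \text{ on }\bar C_0.$$
The first identity proves the vanishing of higher homology.

Suppose $v=\epsilon c$ with $c\in C_0$, and $I(v,\cdot)=0$. Since $\mu$ is constant on orbits, (5) with $n=0$ shows that $\phi(sv)=0$ for all $\phi$. So $sv=0$, and the second identity shows that $c$ is a boundary in $\bar C_0$. Thus $v$ vanishes in $(V_{\Sigma,e})_{H,\chi}$. ∎

**Theorem 4.** *If $(H,\chi)$ satisfies (G1) and (G2), both conclusions of Theorem A hold for every admissible $(H,\chi)$-integrable $V$.*

*Proof.* The representation $V$ is the directed union of the $V_{\Sigma,e}$, and homology commutes with directed unions. So Proposition 3 gives conclusion 1. It also shows that $I$ has zero kernel in $V_{H,\chi}$.

For the other side, apply this to $(\tilde V,\chi^{-1})$. It has the same relevant facets, and its period is the transpose of $I$ by unimodularity. Finally, if $V_{H,\chi}$ is finite-dimensional, nondegeneracy makes $\tilde V\to(V_{H,\chi})^*$ surjective. ∎

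## 4. Reductive subgroups

Condition (G1) holds whenever $H$ is open in the group of $F$-points of an algebraic subgroup. Indeed, $H/(H\cap Z_G)$ is then a closed subgroup of the adjoint group $G_{\rm ad}$, which acts properly on $\mathcal B$.

For (G2) we use the following theorem.

**Landvogt's theorem** [La, Theorem 2.2.1]. *An inclusion $G_1\subset G_2$ of connected reductive $F$-groups admits a $G_1$-equivariant map of extended buildings that sends each apartment affinely into an apartment.*

*Proof of Theorem A.* Let $H^\circ$ be the group of $F$-points of the identity component. Let $Y\subset\mathcal B$ be the image of its extended building. Then $Y$ is convex, and $Y=H^\circ\Omega$ for a compact set $\Omega$. There are only finitely many translates $hY$ with $h\in H$. Put
$$\Sigma_R=\{x\in\mathcal B:d(x,hY)\le R\text{ for all }h\in H\}.$$
In a CAT(0) space, the distance to a convex set is a convex function. So the sets $\Sigma_R$ are closed, convex and $H$-invariant, and they exhaust $\mathcal B$. Each lies in the $H^\circ$-translates of a bounded set, so it meets finitely many orbits of facets. Thus (G2) holds and Theorem 4 applies. ∎

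*Proof of Corollary B.* Part 1 follows from nondegeneracy.

Fix a nonempty $\Sigma=\Sigma_R$. The spaces $V_{\Sigma,e}$ increase with $e$ and exhaust $V$. If $v\in V_{\Sigma,e}$ vanishes in $V_{H,\chi}$, then $I(v,\cdot)=0$. So $(V_{\Sigma,e})_{H,\chi}\to V_{H,\chi}$ is injective by Proposition 3. Taking the Euler characteristic of $\bar C_\bullet$ gives
$$m(V,\chi)=\lim_{e\to\infty}\ \sum_{n\ge0}(-1)^n\sum_{\boldsymbol\tau=(\tau_0<\dots<\tau_n)}\dim\operatorname{Hom}_{H_{\boldsymbol\tau}}\big(V^{U_{\tau_n}},\chi\big).$$
Here the inner sum is over the finitely many $H$-orbits of flags in $\mathcal F$.

Each dimension is the trace of the average of $\chi(h)^{-1}h\,p_{\tau_n}$ over representatives of the finite group $H_{\boldsymbol\tau}/Z(H\cap U_{\tau_n})$. This average is given by an element of $C_c^\infty(G)$ independent of $V$, which proves part 2.

In the family of part 3, each such trace is continuous in $\eta$ and is an integer. It is therefore constant. ∎

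## 5. Whittaker inductions

We use the notation of Theorem C. By $\mathfrak{sl}_2$-theory:

- $\mathfrak g_2$ generates $\mathfrak n$;
- $[\mathfrak g_0,f]=\mathfrak g_{-2}$;
- $(\operatorname{ad}f)^{2j}:\mathfrak g_{2j}\to\mathfrak g_{-2j}$ is bijective for $j>0$.

Let $\delta=\det\operatorname{Ad}|_{\mathfrak n}$, an algebraic character of $P$. Fix bases, and for $Y\in\mathfrak g_{-2}$ put
$$\Pi(Y)=\prod_{j>0}\det\big((\operatorname{ad}Y)^{2j}:\mathfrak g_{2j}\to\mathfrak g_{-2j}\big).$$
Then
$$\Pi(f)\neq0,\qquad\Pi(\operatorname{Ad}(m)^{-1}f)=\delta(m)^2\,\Pi(f)\quad(m\in M).\tag{6}$$
In particular $\delta^2=1$ on $L$, so $H$ and the $H_k$ are unimodular.

### 5.1. The geometric condition

**Lemma 5.** *Each $(H_k,\chi)$ satisfies (G2).*

*Proof.* Let $N'=\ker\xi$, and let $Q$ be the algebraic group $Z_GLN'$. The variety $P/N'\cong M\times\mathbb G_a$ is affine, and $P/Q$ is its quotient by a free action of a reductive group. So $P/Q$ is affine. Embed it as the closed orbit of a vector $w_0$ in an $F$-rational representation $E_0$ of $P/Z_G$.

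The line bundle on $G/P$ with fibre $\delta^{-1}$ is anticanonical, hence ample. For large $d$, the bundle with fibre $E_0^*\otimes\delta^{-2d}$ is therefore generated by its global sections. Dually, $E_0\otimes\delta^{2d}$ embeds $P$-equivariantly in a representation of $G_{\rm ad}$. So does $\delta^2$, as the line $(\bigwedge^{\rm top}\mathfrak n)^{\otimes2}$.

Hence there is a faithful representation $E$ of $G_{\rm ad}$ that contains the $P$-module $(E_0\otimes\delta^{2d})\oplus\delta^2$. Let $w=(w_0,1)\in E$. It is fixed by $Q$. Since $N_k/N'$ is compact, the set $H_kw$ is compact.

The extended building of $\mathrm{GL}(E)$ is the space of ultrametric norms on $E$. On each of its apartments, the logarithm of the norm of a fixed nonzero vector is a maximum of affine functions. Landvogt's theorem thus gives norms $\|\cdot\|_x$, for $x\in\mathcal B$, such that $\|gw'\|_{gx}=\|w'\|_x$ and $x\mapsto\log\|w'\|_x$ is continuous and convex for $w'\ne0$. The sets
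$$\Sigma_R=\{x\in\mathcal B:\|hw\|_x\le R\text{ for all }h\in H_k\}$$
are closed, convex and $H_k$-invariant, and they exhaust $\mathcal B$.

Fix $R$ and $e$. By the Iwasawa decomposition, $\mathcal B=P\Omega$ for a compact set $\Omega$. Choose an $\mathcal O$-lattice $\Lambda\subset\mathfrak g_2$ such that $\exp\Lambda\subset U_\tau$ for every facet $\tau$ meeting $\Omega$.

Let $\sigma$ be $e$-relevant and $x\in\sigma\cap\Sigma_R$. Write $x\in g\Omega$ with $g=nm\in P$. The bounds below are independent of $\sigma$.

For $X\in\Lambda$, the element $g\exp(X)g^{-1}$ lies in $N\cap U_\sigma$. Its image under $\xi$ is $\kappa(\operatorname{Ad}(m)^{-1}f,X)$. These values form a fractional ideal $\mathfrak a$. Relevance implies that $\psi$ is trivial on $\mathfrak a\cap(2\varpi^k)^{-1}\mathcal O$. As $k\ge1$, this forces $\mathfrak a\subset\mathcal O$. So $\operatorname{Ad}(m)^{-1}f$ is bounded, and by (6), $|\delta(m)|$ is bounded above.

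Since $\|w\|_x\le R$, the vector
$$g^{-1}w=\big(\delta(m)^{-2d}g^{-1}w_0,\ \delta(m)^{-2}\big)$$
is bounded. It follows that $g^{-1}w_0$ is bounded in $E_0$.

The $P$-orbits in $(P/Q)(F)$ are open, hence closed. So $g$ lies in $Q(F)$ times a fixed compact set. The group $Z_G(F)L(F)N'(F)$ has finite index in $Q(F)$, and $Z_G$ acts trivially on $\mathcal B$. Therefore $\sigma$ lies in one of finitely many $H_k$-orbits. ∎

### 5.2. The main assertion of Theorem C

Let $I_k$ be the period over $H_k/Z$. By Lemma 5, Theorem 4 applies to every $H_k$. A projective resolution for $H/Z$ remains projective on open subgroups, and $H$-coinvariants are the direct limit of the $H_k$-coinvariants. Hence, for $i>0$,
$$H_i(H/Z,V\otimes\chi^{-1})=\varinjlim_kH_i(H_k/Z,V\otimes\chi^{-1})=0.$$

Put $A_k=\lambda(1+\varpi^k\mathcal O)$. This compact group centralizes $L$, and $\xi(\lambda(t)n\lambda(t)^{-1})=t^2\xi(n)$. For large $k$, squaring maps $1+\varpi^k\mathcal O$ isomorphically onto $1+2\varpi^k\mathcal O$. So the average of $\psi(-t^2\xi(n))$ over $t\in1+\varpi^k\mathcal O$ is $\psi(-\xi(n))1_{N_k}(n)$. With $\operatorname{vol}(A_k)=1$, we obtain
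$$I_k(v,\tilde v)=\int_{A_k}I_j(av,a\tilde v)\,da\qquad(j\ge k).$$

If $A_k$ fixes both $v$ and $\tilde v$, then $I_j(v,\tilde v)$ is constant for $j\ge k$. This defines $I$. It is $H$-equivariant in each variable, because $I_j$ is $H_j$-equivariant.

If $A_k$ fixes $v$, the same formula gives $I_k(v,\tilde v)=I(v,\int_{A_k}a\tilde v\,da)$ for every $\tilde v$. Thus $I(v,\cdot)=0$ implies $I_k(v,\cdot)=0$. By Theorem 4, $v$ then vanishes in $V_{H_k,\chi}$, and hence in $V_{H,\chi}$. The other variable is treated in the same way. ∎

### 5.3. Convergence

It remains to check integrability in cases (a) and (b).

Choose a minimal parabolic subgroup $P_0=M_0N_0\subset P$ with $M_0\subset M$, and let $\bar P_0$ be its opposite. Let $K$ be a special maximal compact subgroup in good position, and take the norm defining $\varsigma$ to be $K$-invariant. Define $u(\bar pg)=\delta_{\bar P_0}(\bar p)^{1/2}$ for $\bar p\in\bar P_0$ and $g\in K$, where $\delta_{\bar P_0}$ is the modulus character. Write $\Xi=\Xi^G$.

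We use the following estimates of Harish-Chandra [W1, §§II.1–II.4].

- **(E1)** For a suitable Haar measure, $\Xi(g)=\int_{N_0}u(n)u(ng)\,dn$. On $N_0$ we have $u\ll\exp(-c_0\varsigma)$ for some $c_0>0$. Also $\int_{N_0}u^{1+s}<\infty$ for $s>0$.
- **(E2)** There is $d$ such that $\delta_{P_0}(a)^{1/2}\ll\Xi(a)\ll\delta_{P_0}(a)^{1/2}\varsigma(a)^d$ for $a\in M_0$ contracting $N_0$. There is $c_1$ such that $\Xi(gg')\ll\exp(c_1\varsigma(g))\,\Xi(g')$.
- **(E3)** For every $d$ there is $d'$ such that, for $m\in M$,
$$|\delta(m)|^{1/2}\int_N\Xi(mn)\varsigma(mn)^{-d'}dn\ll\Xi^M(m)\varsigma(m)^{-d}.$$

**Lemma 6.** *There is $\varepsilon>0$ such that $\int_{N_k}\Xi(n)\exp(\varepsilon\varsigma(n))\,dn<\infty$ for every $k$.*

*Proof.* Let $\ell:N_0\to F$ be an algebraic homomorphism that is nontrivial on each simple root group. Choose a cocharacter $\gamma$ of the maximal split torus on which all simple roots take the same value $b>0$. Put $a=\gamma(\varpi)$ and $\Delta=\delta_{P_0}(a)^{-1}$.

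*Step 1: a bound for Jacquet integrals.* The function $u^{1+s}$ is the spherical vector in the normalized induced representation $\operatorname{Ind}_{\bar P_0}^G\delta_{\bar P_0}^{s/2}$. We identify these representations with one vector space by restriction to $K$. For $x\in F^\times$, the Jacquet integral
$$W_{s,x}(v)=\int_{N_0}v(n)\psi(x\ell(n))\,dn$$
converges for $\operatorname{Re}s>0$ and extends to an entire function of $s$ [CaS, §2]. Put $J(s,x)=W_{s,x}(u^{1+s})$. We claim that, uniformly for $s$ near $0$,
$$|J(s,x)|\ll|x|^{-1/4}\qquad(x\in\mathcal O\setminus\{0\}).\tag{7}$$

Choose a compact open subgroup $U\subset K$ with an Iwahori factorization and with $\ell(U\cap N_0)\subset\mathcal O$. Let $p_U$ be averaging over $U$. For $U$-fixed $v$ and $j\ge0$,
$$(p_Uap_U)^jv=p_Ua^jv=p_{U\cap N_0}a^jv.$$
Let $B_s=\Delta^{(1-s)/2}p_Uap_U$. This is a holomorphic family of operators on the finite-dimensional space of $U$-fixed vectors. For nonzero $x\in\mathcal O$, the form $W_{s,x}$ is $(U\cap N_0)$-invariant. The substitution $n\mapsto a^jna^{-j}$ therefore gives
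$$J(s,\varpi^{bj}x)=\Delta^{j(1-s)/2}W_{s,x}(a^ju^{1+s})=W_{s,x}(B_s^ju^{1+s}).$$

The matrix entries of $B_0^j$ are $O(\Delta^{j/2}\Xi(a^j))$. By (E2), they grow at most polynomially in $j$. So $\|B_0^{j_0}\|<q^{bj_0/4}$ for some $j_0\geq1$. This inequality persists for $s$ near $0$, so $\|B_s^j\|\ll q^{bj/4}$ there.

Conjugation by $\gamma(t)$, for $t$ near $1$, shows that the restriction of $W_{s,x}$ to $U$-fixed vectors is locally constant in $x$, uniformly in $s$. Letting $x$ range over the compact set $0\le\operatorname{val}x<b$ proves (7).

*Step 2: positivity.* Put
$$\omega(t)=\int_{\mathcal O}(1+\operatorname{val}x)\psi(xt)\,dx=\sum_{j\ge0}q^{-j}1_{|t|\le q^j}\asymp(1+|t|)^{-1}.$$
For $\operatorname{Re}s>0$,
$$\iint_{N_0^2}u(n)^{1+s}u(n')^{1+s}\omega\big(\ell(n')-\ell(n)\big)\,dn\,dn'=\int_{\mathcal O}(1+\operatorname{val}x)J(s,x)J(s,-x)\,dx.$$
By (7), the right side is holomorphic near $s=0$. The left side is a Dirichlet series with nonnegative coefficients. By Landau's theorem it converges at some $s=-\eta<0$.

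Take $\varepsilon=c_0\eta$. Using (E1) and $\varsigma(n^{-1}n')\le\varsigma(n)+\varsigma(n')$, we obtain
$$\int_{N_0}\Xi(n)\exp(\varepsilon\varsigma(n))\,(1+|\ell(n)|)^{-1}\,dn<\infty.\tag{8}$$

*Step 3: passing to $N_k$.* For $n\in N$, let $X_n$ be the $\mathfrak g_2$-component of $\log n$. Since $\mathfrak g_2$ generates $\mathfrak n$, we have $|\ell(n)|\ll\|X_n\|$. Restrict (8) to the product of $N$ with a compact open subgroup of $N_0\cap M$. This gives
$$\int_N\Xi(n)\exp(\varepsilon\varsigma(n))\,(1+\|X_n\|)^{-1}\,dn<\infty.\tag{9}$$

The map $m\mapsto\operatorname{Ad}(m)^{-1}f$ from $K\cap M$ to $\mathfrak g_{-2}$ is a submersion. So the image of Haar measure has compact support and bounded density. Since $\xi(mnm^{-1})=\kappa(\operatorname{Ad}(m)^{-1}f,X_n)$, it follows that
$$\operatorname{vol}\{m\in K\cap M:mnm^{-1}\in N_k\}\ll_k(1+\|X_n\|)^{-1}.$$
The functions $\Xi$ and $\varsigma$ and the measure $dn$ are invariant under conjugation by $K\cap M$. Averaging $1_{N_k}$ over this group and applying (9) proves the lemma. ∎

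*Proof of Theorem C(a).* First, $\int_{L/Z}\Xi^M\varsigma^d<\infty$ for every $d$. To see this, use the Cartan decomposition of $L^\circ$ and (E2) for $M$. They bound $\int_{L/Z}\Xi^M$ below by a constant times a sum $\sum_yq^{-\beta(y)}$. Here $y$ runs over the dominant cocharacters of a maximal split torus of $L^\circ$, modulo those central in $G$. The function $\beta$ is linear on each cone of a finite rational simplicial subdivision. The same estimates bound $\int_{L/Z}\Xi^M\varsigma^d$ above by this sum with a polynomial factor inserted.

Convergence of the first sum forces $\beta>0$ on the generators of each cone. So $\beta(y)\gg\|y\|$, and the second sum converges too.

Matrix coefficients of an irreducible tempered representation are $O(\Xi)$ [CHH]. For $l\in L$, split $N_k$ according to whether $\varsigma(n)\le R\varsigma(l)$. Apply (E3) to the first part, and (E2) with Lemma 6 to the second. This gives
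$$\int_{N_k}\Xi(ln)\,dn\ll_{k,R}\Xi^M(l)\varsigma(l)^{d'}+\exp\big((c_1-\varepsilon R)\varsigma(l)\big).$$
The first term is integrable on $L/Z$. So is the second for large $R$, because $L/Z$ has at most exponential volume growth. ∎

*Proof of Theorem C(b).* Matrix coefficients of a discrete series are $O(\Xi\varsigma^{-d'})$ for every $d'$ [W1, III.1.2]. By (E3) and the hypothesis, they are integrable over all of $H/Z$. ∎
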